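\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\title[Local comparisons for mean-field thresholds]{Local comparisons for mean-field thresholds:\\ spread-out percolation and frogs\\ beyond polynomial growth}
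\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a heat-kernel criterion for percolation to occur as soon as the mean degree slightly exceeds one. The proof starts from the sign clusters of the Gaussian free field and exchanges the field for a constant, site by site, by comparing probabilities of hitting two sets. We apply the criterion to vertex-transitive graphs of superlinear growth. On every such graph, the critical probability of range-$r$ percolation is asymptotic to the inverse degree, and the frog model survives at any positive density once the lifetime of the frogs is large enough. The first statement was known for polynomial growth, and the second for polynomial growth and for nonamenable graphs. We also show that a vertex-transitive graph is amenable if and only if the frog model with infinite lifetime is recurrent at every positive density.
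\end{abstract}

\maketitle

\section{Introduction}
A percolation cluster cannot grow faster than a branching process, so an infinite cluster requires a mean degree of at least one. When the edges are spread over a large region, a growing cluster rarely runs into itself, and one expects this bound to be almost attained. For $\Z^d$ with $d\ge2$ this is a theorem of Penrose~\cite{Pen93}, which Spanos and Tointon~\cite{ST24} extended to vertex-transitive graphs of superlinear polynomial growth.

The usual tools for such statements depend on the geometry at large scales. Under polynomial growth one can renormalize, and under strong expansion one can compare with a branching process at all times. Neither tool applies to amenable graphs of superpolynomial growth, such as Cayley graphs of lamplighter groups or of groups of intermediate growth. The same gap appears for the frog model with finite lifetime. Angel, de la Riva, Hermon and Shi~\cite{ADHS25} proved that it has a phase transition in the lifetime on nonamenable graphs and on graphs of superlinear polynomial growth, which left the other transitive graphs of superlinear growth open.

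In this paper we close both gaps. We build on the local-to-global principle of B\"aumler, Jahnel, K\"oppl, Lodewijks, Reeves and T\'obi\'as~\cite{BJK+25}: once the rest of the configuration is known, a connection event depends on a single site only through whether that site reaches one or two given sets. Local laws can therefore be exchanged one site at a time, without stochastic domination. We apply this to the white-noise part of the Gaussian free field, whose slightly shifted positive clusters are known to percolate. The principle replaces the unbounded random weight of a site by its root mean square. Since a standard Gaussian variable $\xi$ satisfies $2\bE[\xi_+^2]=1$, the resulting Bernoulli model has mean degree close to one.

As applications, we find the asymptotic threshold of spread-out percolation and prove survival of the frog model on all transitive graphs of superlinear growth. We then characterize amenability by recurrence of the frog model. The sharp constant is essential for our treatment of frogs, because a second use of the principle compares frogs of density $\lambda$ with percolation of mean degree only $1+\lambda/8$.

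\medskip
Section~\ref{sec:main} contains the criterion and its proof. Section~\ref{sec:app} contains the three applications, together with the earlier work on each of them.

\section{Setting and main results}\label{sec:main}
Let $V$ be a countably infinite set and $o\in V$. Let $J=(J(x,y))_{x,y\in V}$ be a symmetric matrix with nonnegative entries and row sums one. We assume that, for some $D\ge2$, every nonzero entry of $J$ is at least $1/D$. The set $\cE$ of \emph{edges} consists of the pairs $\{x,y\}$ with $x\ne y$ and $J(x,y)>0$. Each vertex has at most $D$ neighbors, so the ball $B(x,k)$ of radius $k$ in $(V,\cE)$ has at most $D^{k+1}$ vertices. We identify a configuration with its set of open edges, and we write $\bP$ and $\bE$ for probability and expectation on auxiliary spaces.

\subsection{The percolation model}
Under $\P_\beta$, the edges $\{x,y\}\in\cE$ are open independently with probabilities $1-\e^{-\beta J(x,y)}$. The expected number of open self-avoiding paths of length $n$ from $o$ is at most $\beta^n$, so all clusters are finite if $\beta<1$. We measure how spread out $J$ is by
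\[
\Theta=\Theta(J):=\sqrt{\log D}\,\sum_{n\ge1}\sqrt{n\,u_n},\qquad\text{where}\quad u_n:=\sup_{x\in V}J^{2n}(x,x).
\]
Since $u_1\ge1/D$ and $D\log D\ge1$, we always have $\Theta\ge1/D$.

\begin{theorem}[Mean-field criterion]\label{thm:main}
If $100\,\Theta\le\eps\le1$, then
\[
\P_{1+\eps}[o\leftrightarrow\infty]\ge\eps/24\qquad\text{for every }o\in V.
\]
\end{theorem}

In particular, the critical value of $\beta$ lies between $1$ and $1+100\,\Theta$ whenever $\Theta\le1/100$. No transitivity or expansion is assumed.

The closest earlier result is that of Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY20}, who deduced $p_c<1$ from heat-kernel decay on graphs of bounded degree; see~\cite{EST25} for a different approach under uniform transience. We take two ideas from~\cite{DGRSY20}: to start from the free field, and to pay for its large values by sprinkling, scale by scale. The white-noise part of the field has variance one however small $\Theta$ is, so it cannot be removed in that way at small cost. This is the part we treat by local comparison.

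\subsection{Discrete interpolation inequalities}
Fix a finite set $\Lambda\subset V$ containing $o$, and let $F$ be the event that an open path joins $o$ to $V\setminus\Lambda$. For weights $w\colon V\to[0,\infty)$ and $\gamma\ge0$, let $f_\gamma(w)$ be the probability of $F$ when the edges are open independently with probabilities
\[
1-\exp\big(-J(x,y)(2w_xw_y+\gamma)\big).
\]
The first inequality is an instance of the two-set comparison that was used for bidirectional models in~\cite{BJK+25}. A closely related bound for epidemics with random vertex weights is due to Meester and Trapman~\cite{MT11}.

\begin{proposition}[Interpolation of weights]\label{prop:weights}
Let $v,\gamma\ge0$, and let $(w_x)_{x\in V}$ be independent nonnegative random variables with $\bE[w_x^2]\le v^2$. Then $\bE[f_\gamma(w)]\le\P_{2v^2+\gamma}[F]$.
\end{proposition}

From now on assume $\Theta\le1/100$, and let $J_\Lambda$ be the restriction of $J$ to $\Lambda\times\Lambda$. The trace of $J_\Lambda^{2n}$ is at most $|\Lambda|u_n$, which tends to zero, so all eigenvalues of $J_\Lambda$ lie in $(-1,1)$. Let $\xi=(\xi_x)_{x\in\Lambda}$ be independent standard Gaussian variables and let $a\in(0,1]$. Put $\phi_x:=a$ for $x\notin\Lambda$, and
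\begin{equation}\label{eq:phi}
\phi_x:=a+\big((I-J_\Lambda)^{-1/2}\xi\big)_x=a+\xi_x+\sum_{n\ge1}b_n(J_\Lambda^n\xi)_x\qquad\text{for }x\in\Lambda,
\end{equation}
where $b_n=4^{-n}\binom{2n}{n}\le n^{-1/2}$. This is the Gaussian free field with boundary value $a$. Note that $(J_\Lambda^n\xi)_x$ is centered Gaussian with variance $J_\Lambda^{2n}(x,x)\le u_n$. The next statement is known~\cite{Lup16,DGRSY20}, and we include its short proof.

\begin{proposition}[Free field]\label{prop:field}
We have $\bE[f_0(\phi_+)]\ge a/3$, where $\phi_+=\max\{\phi,0\}$.
\end{proposition}

The second interpolation removes the sum in~\eqref{eq:phi}.

\begin{proposition}[Interpolation of defects]\label{prop:defects}
Let $w_x:=(\xi_x+a+10\,\Theta)_+$ for $x\in\Lambda$ and $w_x:=a$ otherwise. Then $\bE[f_0(\phi_+)]\le\bE[f_\Theta(w)]$.
\end{proposition}

We first combine the three propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
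Take $a=\eps/8$ and $v=2^{-1/2}+a+10\,\Theta$. Since $\bE[(\xi_x)_+^2]=1/2$, the triangle inequality in $L^2$ shows that the weights of Proposition~\ref{prop:defects} satisfy $\bE[w_x^2]\le v^2$. They are independent, and
\[
2v^2+\Theta\le\big(1+\sqrt2\cdot0.225\,\eps\big)^2+0.01\,\eps\le1+\eps.
\]
Propositions~\ref{prop:field}, \ref{prop:defects} and~\ref{prop:weights}, in this order, give
\[
\eps/24\le\bE[f_0(\phi_+)]\le\bE[f_\Theta(w)]\le\P_{1+\eps}[F].
\]
Now let $\Lambda$ increase to $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Only finitely many weights affect $F$. It therefore suffices to show that replacing one weight $w_z$ by the constant $v$ does not decrease $\bE[f_\gamma(w)]$.

Write the configuration as the union of a weighted part, with edge probabilities $1-\e^{-2J(x,y)w_xw_y}$, and an independent part with law $\P_\gamma$. Condition on the second part, on all weights except $w_z$, and on the edges of the weighted part that are not incident to $z$. None of this information involves $w_z$. Let $\zeta$ be the set of open edges revealed. If $\zeta\in F$, then $w_z$ plays no role. Otherwise, let $A$ be the cluster of $o$ in $\zeta$, and let $A'$ be the union of the clusters of $\zeta$ that meet $V\setminus\Lambda$. These sets are disjoint, and all unrevealed edges are incident to $z$. Three cases remain.
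\begin{enumerate}[(1)]
\item If $z\in A$, then $F$ occurs exactly when $z$ has an open edge to $A'$.
\item If $z\in A'$, then $F$ occurs exactly when $z$ has an open edge to $A$.
\item Otherwise, $F$ occurs exactly when $z$ has open edges to both $A$ and $A'$.
\end{enumerate}
Put $g_\alpha(s):=1-\e^{-\alpha s}$ and $\alpha:=2\sum_{y\in A\setminus\{z\}}J(z,y)w_y$, and define $\alpha'$ from $A'$ in the same way. Given $w_z$, the probability of $F$ in the three cases is $g_{\alpha'}(w_z)$, $g_\alpha(w_z)$ and $g_\alpha(w_z)g_{\alpha'}(w_z)$, respectively.

The function $s\mapsto g_\alpha(\sqrt s)^2$ is nondecreasing and concave, because its derivative
\[
\alpha\,\e^{-\alpha\sqrt s}\cdot\frac{1-\e^{-\alpha\sqrt s}}{\sqrt s}
\]
is a product of nonnegative nonincreasing functions. Averaging over $w_z$ alone, Jensen's inequality gives $\bE[g_\alpha(w_z)^2]\le g_\alpha(v)^2$, and likewise for $\alpha'$. By the Cauchy--Schwarz inequality, in each of the three cases the average is at most the value at $w_z=v$.
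\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Let $\cE_\Lambda$ be the set of edges meeting $\Lambda$. The field $\phi$ has mean $a$ and covariance $(I-J_\Lambda)^{-1}$, so its density is proportional to
\[
\prod_{\{x,y\}\in\cE_\Lambda}\exp\big(-\tfrac12J(x,y)(\phi_x-\phi_y)^2\big).
\]
Given $\phi$, open the edges of $\cE_\Lambda$ independently with probabilities $1-\e^{-2J(x,y)(\phi_x\phi_y)_+}$. In the joint density of the field and the edges, a closed edge contributes the factor
\[
\exp\big(-\tfrac12J(x,y)(|\phi_x|+|\phi_y|)^2\big),
\]
which does not depend on the signs. The factor of an open edge is unchanged if both signs are reversed. On the complement of $F$, reversing the sign of $\phi$ on the cluster of $o$ therefore preserves the joint law, and so $\bE[\sgn(\phi_o);F^{\rm c}]=0$.

On $F$, the field is positive along any open path from $o$ to $V\setminus\Lambda$. Hence
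\[
\bE[f_0(\phi_+)]=\bP[F]=\bE[\sgn(\phi_o)]=\bP[|\xi_o|\le a/\sigma],
\]
where $\sigma$ is the standard deviation of $\phi_o$. By~\eqref{eq:phi}, $\sigma\le1+\sum_{n\ge1}b_n\sqrt{u_n}\le2$. Finally, $\bP[|\xi_o|\le a/2]\ge a/3$ for $a\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:defects}]
Call $(x,n)\in\Lambda\times\N$ a \emph{defect} if
\[
(J_\Lambda^n\xi)_x>10\,n\sqrt{u_n\log D}.
\]
This event has probability at most $D^{-50n^2}$. It is increasing in $\xi$ and depends only on the values of $\xi$ in $B(x,n)$. If no pair $(x,n)$ with first coordinate $x$ is a defect, then~\eqref{eq:phi} and $b_n\le n^{-1/2}$ give $(\phi_x)_+\le w_x$.

Let $(U_e)_{e\in\cE}$ be independent uniform variables on $[0,1]$, independent of $\xi$. Let $\omega$ consist of the edges $e=\{x,y\}$ with $U_e<1-\e^{-2J(x,y)w_xw_y}$. Let $\delta_{x,n}$ be the set of all edges at $x$ if $(x,n)$ is a defect, and the empty set otherwise. Fix $M\in\N$. If there is no defect with $n>M$, then the configuration defined by $(U_e)$ and the weights $\phi_+$ is contained in $\omega\cup\bigcup_{x\in\Lambda,\,n\le M}\delta_{x,n}$. Thus
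\begin{equation}\label{eq:start}
\bE[f_0(\phi_+)]\le\bP\Big[\omega\cup\bigcup_{x\in\Lambda,\,n\le M}\delta_{x,n}\in F\Big]+|\Lambda|\sum_{n>M}D^{-50n^2}.
\end{equation}

Let $R_{x,n}$ be the set of edges with both endpoints in $B(x,2n+1)$. Let $\eta_{x,n}$ contain each edge of $R_{x,n}$ with probability $1-\exp(-D^{-7n})$, independently of everything else. This probability is at least $D^{-8n}$. We replace the sets $\delta_{x,n}$ in~\eqref{eq:start} by the sets $\eta_{x,n}$, one at a time and in order of decreasing $n$. We claim that no step decreases the probability of $F$.

Consider the step for $(x,n)$ and write $R=R_{x,n}$. Let $\zeta$ be the union of $\omega$, the sets $\eta_{y,m}$ already introduced, and the sets $\delta_{y,m}$ still present other than $\delta_{x,n}$. All of the latter have $m\le n$. Put
\[
q:=\bP[\zeta\notin F,\ \zeta\cup R\in F].
\]
Let $\mathcal F$ be the $\sigma$-algebra generated by all our variables except the values of $\xi$ in $B(x,n)$. These values affect $w_y$ only for $y\in B(x,n)$, and the remaining sets $\delta_{y,m}$ only for $y\in B(x,2n)$. So they affect $\zeta$ only inside $R$, and the event $\{\zeta\cup R\in F\}$ belongs to $\mathcal F$. Given $\mathcal F$, the event $\{\zeta\notin F\}$ is decreasing in $\xi$, while the event that $(x,n)$ is a defect is increasing. Since $\delta_{x,n}\subseteq R$, the Harris inequality, applied conditionally on $\mathcal F$, yields
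\begin{equation}\label{eq:loss}
\bP[\zeta\cup\delta_{x,n}\in F]\le\bP[\zeta\in F]+D^{-50n^2}q.
\end{equation}

Now suppose that $\zeta\notin F$ and $\zeta\cup R\in F$. Choose a path in $\zeta\cup R$ from $o$ to $V\setminus\Lambda$, and let $y$ and $y'$ be its first and last vertices in $B(x,2n+1)$. Its parts before $y$ and after $y'$ lie in $\zeta$. The vertices $y$ and $y'$ can be joined through $x$ by at most $4n+2\le6n$ edges of $R$. If all of these belong to $\eta_{x,n}$, then $\zeta\cup\eta_{x,n}\in F$. As $\eta_{x,n}$ is independent of $\zeta$,
\begin{equation}\label{eq:gain}
\bP[\zeta\cup\eta_{x,n}\in F]\ge\bP[\zeta\in F]+D^{-48n^2}q.
\end{equation}
Comparing~\eqref{eq:loss} with~\eqref{eq:gain} proves the claim.

For each $n$, a given edge $\{y,z\}$ lies in $R_{x,n}$ for at most $D^{2n+2}\le D^{4n}$ vertices $x$. Moreover,
\[
\sum_{n\ge1}D^{4n}D^{-7n}\le D^{-2}\le\Theta\,J(y,z).
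\]
The union of all sets $\eta_{x,n}$ is therefore stochastically dominated by $\P_\Theta$, and it is independent of $\omega$. Hence the probability on the right of~\eqref{eq:start} is at most $\bE[f_\Theta(w)]$. Letting $M\to\infty$ completes the proof.
\end{proof}

\section{Applications}\label{sec:app}
Throughout this section, $G$ is an infinite, connected, vertex-transitive graph of finite degree $\Delta$ with vertex set $V$. We write $P$ for the transition matrix of simple random walk and $\vol(R)$ for the size of a ball of radius $R$ in $G$. For a symmetric stochastic matrix $Q$, put
\[
\cD_Q(h):=\langle h,(I-Q)h\rangle=\frac12\sum_{x,y}Q(x,y)(h(x)-h(y))^2.
\]

We use the following standard facts; see~\cite[Sections~4, 5 and~14]{Woe00}. By the theorems of Gromov and Trofimov, either $\vol(R)\asymp R^d$ for an integer $d\ge1$, or $\vol(R)/R^k\to\infty$ for every $k$. We speak of \emph{polynomial} and \emph{superpolynomial} growth, and of \emph{superlinear} growth in all cases except $d=1$. Under superpolynomial growth, for every $k>2$ there is $C_k<\infty$ such that
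\begin{equation}\label{eq:nash}
\|h\|_2^{2+4/k}\le C_k\,\cD_P(h)\,\|h\|_1^{4/k}\qquad\text{and}\qquad P^{2n}(x,x)\le C_k\,n^{-k/2}
\end{equation}
for all finitely supported $h$, all $x\in V$ and all $n\ge1$.

\subsection{Spread-out percolation}
Let $G_r$ be the graph on $V$ that joins distinct vertices at distance at most $r$ in $G$. Let $d_r=\vol(r)-1$ be its degree and $p_c(G_r)$ its critical probability for Bernoulli bond percolation.

\begin{theorem}[Spread-out limit]\label{thm:spread}
If $G$ has superlinear growth, then $d_r\,p_c(G_r)\to1$ as $r\to\infty$. If the growth is superpolynomial, then
\[
1\le d_r\,p_c(G_r)\le1+d_r^{-1/2+o(1)}.
\]
\end{theorem}

\begin{proof}
For superlinear polynomial growth, the limit is the theorem of Spanos and Tointon~\cite{ST24}. Assume superpolynomial growth. The lower bound follows by counting paths. For the upper bound, let $r\ge2$, let $J$ be the transition matrix of simple random walk on $G_r$, and take $D=d_r$. Clearly $u_n\le1/d_r$. We need a second bound on $u_n$ that is uniform in $r$.

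If $x$ and $y$ are adjacent in $G$, they have at least $\vol(r-1)-2\ge d_r/(3\Delta)$ common neighbors in $G_r$. Thus $\sum_z\min\{J(x,z),J(y,z)\}\ge1/(3\Delta)$. Applying $J$ once more cannot decrease this overlap, so the same bound holds for $J^2$. Summing the inequality $(h(x)-h(y))^2\le2(h(x)-h(z))^2+2(h(y)-h(z))^2$ over $z$ with weights $\min\{J^2(x,z),J^2(y,z)\}$ gives
\[
\frac{(h(x)-h(y))^2}{3\Delta}\le2\sum_zJ^2(x,z)(h(x)-h(z))^2+2\sum_zJ^2(y,z)(h(y)-h(z))^2.
\]
Multiplying by $P(x,y)/2$ and summing over $x$ and $y$, we obtain $\cD_P\le12\Delta\,\cD_{J^2}$.

Apply this and~\eqref{eq:nash} to $h=J^n(o,\cdot)$, for which $\|h\|_1=1$ and $\|h\|_2^2=u_n$. We get
\[
u_n-u_{n+1}=\cD_{J^2}(h)\ge c_k\,u_n^{1+2/k},\qquad c_k:=(12\Delta C_k)^{-1}.
\]
By convexity, $u_{n+1}^{-2/k}-u_n^{-2/k}\ge2c_k/k$. Hence $u_n\le C_k'n^{-k/2}$, with $C_k'$ independent of $r$.

For $k>8$, a weighted geometric mean of the two bounds gives $u_n\le C_k''d_r^{-1+8/k}n^{-4}$. Therefore $\Theta=O(d_r^{-1/2+4/k}\sqrt{\log d_r})$ for every such $k$. For large $r$, Theorem~\ref{thm:main} applies with $\eps=100\,\Theta$ and shows that
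\[
p_c(G_r)\le1-\e^{-(1+\eps)/d_r}\le(1+100\,\Theta)/d_r.\qedhere
\]
\end{proof}

For $\Z^d$ the limit goes back to~\cite{Pen93}; see also~\cite{BJR07}. For nonamenable $G$, it would follow from the expansion bound of Benjamini and Schramm~\cite{BS96} if the spectral radius of the walk on $G_r$ tended to zero, but our proof does not need this. Easo and Hutchcroft~\cite{EH23} proposed a bound of the form $p_c\le C/\text{degree}$ with one constant $C$ for all transitive graphs of superlinear growth. We do not address such uniformity in the graph. Theorem~\ref{thm:spread} instead identifies the exact constant along the sequence $(G_r)$.

\subsection{Frog models with finite lifetime}
Place independent $\mathrm{Poisson}(\lambda)$ numbers of sleeping frogs on the vertices of $G$, and wake those at $o$. An awake frog performs a simple random walk with jump rate one for $t$ units of time, and it wakes the frogs at every vertex it visits. Let $\cK$ consist of $o$ and all visited vertices. We write $\bP_{\lambda,t}$ for the law of the model and set
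\[
t_c(\lambda):=\inf\{t>0\colon\bP_{\lambda,t}[|\cK|=\infty]>0\}.
\]

\begin{theorem}[Survival at every density]\label{thm:frog}
If $G$ has superlinear growth, then $1/\lambda\le t_c(\lambda)<\infty$ for every $\lambda>0$. If the growth is superpolynomial, then $t_c(\lambda)=\lambda^{-1+o(1)}$ as $\lambda\downarrow0$.
\end{theorem}

The proof uses the one-set form of the local-to-global principle~\cite{BJK+25}. Earlier versions are due to McDiarmid~\cite{McD81} and Kuulasmaa~\cite{Kuu82}, and related orders were applied to frogs in~\cite{JJ18}. Given sets $N(x)\subseteq V$, draw an arrow from each $x$ to every point of $N(x)$, and write $o\rightsquigarrow B$ if a directed path leads from $o$ to $B$.

\begin{lemma}[Local-to-global]\label{lem:local}
Let $(N(x))_{x\in V}$ and $(N'(x))_{x\in V}$ be two families of independent random sets such that
\[
\bP[N(x)\cap A\ne\emptyset]\le\bP[N'(x)\cap A\ne\emptyset]\qquad\text{for all }x\in V\text{ and }A\subseteq V.
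\]
Then, for every $B\subseteq V$, the event $\{o\rightsquigarrow B\}$ is at least as likely for $N'$ as for $N$.
\end{lemma}

\begin{proof}
By monotone convergence, we may delete all arrows that start outside a fixed finite set. Replace $N(z)$ by $N'(z)$ for one $z$ at a time. Given the other sets, the event is either already decided or equal to $\{N(z)\cap A\ne\emptyset\}$, where $A$ is the set of vertices from which $B$ can be reached without visiting $z$. So no replacement decreases its probability.
\end{proof}

At small $\lambda$, most sites carry no frog, so we cannot apply the lemma to the frogs born at a site. The remedy is to count the frog that discovers a site as one of its offspring. This produces a degree-constrained model of the kind studied on $\Z^d$ in~\cite{BJK+25,LXZ26}, with mean out-degree slightly above one.

\begin{proposition}[Frogs and Bernoulli percolation]\label{prop:frog}
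Let $\lambda\in(0,1]$ and $T\in\N$. Put $\mu=\lambda/4$ and $m=\lceil\mu^{-1}\log(2/\mu)\rceil$, and let $\P_\beta$ be the percolation model for $J=P^T$. If $t\ge2mT$, then
\[
\bP_{\lambda,t}[\cK\cap B\ne\emptyset]\ge\frac\mu2\,\P_{1+\mu/2}[o\leftrightarrow B]\qquad\text{for all }B\subseteq V\setminus\{o\}.
\]
\end{proposition}

\begin{proof}
A frog makes at least $mT$ jumps during its life with probability at least $1/2$, independently of where it jumps. By thinning, we find at each vertex two independent $\mathrm{Poisson}(\mu)$ families of such frogs, which we call \emph{starters} and \emph{substitutes}. We group the first $mT$ jumps of each of them into $m$ \emph{leaps}, each with transition matrix $J$.

We explore a subset $S$ of $\cK$ using a queue of \emph{runners}. A runner is a relay of frogs. Initially $S=\{o\}$, and every starter at $o$ begins a runner. At each step we remove the first runner from the queue and reveal the next leap of its current frog, say to $y$. If $y\in S$, the runner is discarded. Otherwise we add $y$ to $S$ and append one new runner for each starter at $y$. If $y$ has a substitute, one such frog takes over the arriving runner. If it has none and the current frog has made all its $m$ leaps, the runner is \emph{exhausted}. A runner that is not exhausted returns to the queue, unless it is stopped by the rule below. Every frog used has been woken, so $S\subseteq\cK$.

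For a given runner, let $\sigma_j$ indicate whether the $j$-th vertex that it adds to $S$ has a substitute. Each vertex is inspected only once. The exploration therefore has the same law as if every runner carried its own i.i.d.\ sequence $(\sigma_j)$, with $\bP[\sigma_j=0]=\e^{-\mu}$, independent of all leaps and all numbers of starters. The runner is exhausted at the first index $L\ge m$ with $\sigma_{L-m+1}=\dots=\sigma_L=0$. The event $\{L\ge j\}$ is increasing in $(\sigma_i)$, so the Harris inequality gives
\[
\kappa_j:=\bP[L=j\mid L\ge j]\le\kappa:=\e^{-\mu m}\le\mu/2.
\]
The stopping rule is as follows. When a runner adds its $j$-th vertex, we toss an independent coin and stop the runner with probability $(\kappa-\kappa_j)/(1-\kappa_j)$. The probability that it is neither exhausted nor stopped at its first $j$ vertices is then
\[
\prod_{i\le j}(1-\kappa_i)\,\frac{1-\kappa}{1-\kappa_i}=(1-\kappa)^j.
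\]
Thus the runners have independent geometric lifetimes, independent of the leaps and of the numbers of starters.

By the lack of memory, $S$ has the law of the set reached from $o$ for the following independent sets. For $x\ne o$, the set $N'(x)$ consists of $X+Y$ independent samples from $J(x,\cdot)$, where $X\sim\mathrm{Bernoulli}(1-\kappa)$ and $Y\sim\mathrm{Poisson}(\mu)$ are independent. The set $N'(o)$ is defined in the same way with $X=0$. Put $\beta=1+\mu/2$, and for $A\subseteq V$ put $s=\sum_{y\in A}J(x,y)$. For $x\ne o$,
\[
\bP[N'(x)\cap A\ne\emptyset]=1-\big(1-(1-\kappa)s\big)\e^{-\mu s}\ge1-\e^{-(1-\kappa+\mu)s}\ge1-\e^{-\beta s}.
\]
For $x=o$, concavity and $\beta\le2$ give $1-\e^{-\mu s}\ge\frac\mu2(1-\e^{-\beta s})$.

Let $N(x)$ contain each $y$ independently with probability $1-\e^{-\beta J(x,y)}$, except that $N(o)$ is replaced by the empty set with probability $1-\mu/2$. Lemma~\ref{lem:local} applies to $N$ and $N'$. If $N(o)$ is not replaced, the set reached from $o$ has the law of the cluster of $o$ under $\P_\beta$. Indeed, $J$ is symmetric, and an exploration from $o$ tests each pair at most once, from a reached vertex towards an unreached one. The claim follows.
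\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frog}]
The frogs born at one vertex visit on average at most $\lambda t$ other vertices. Counting chains of activations shows that $\cK$ is almost surely finite if $\lambda t<1$. For superlinear polynomial growth, $t_c(\lambda)<\infty$ is proved in~\cite{ADHS25}.

Assume superpolynomial growth and, by monotonicity, $\lambda\le1$. For $J=P^T$ we may take $D=\Delta^T$. By~\eqref{eq:nash}, for every $k>6$,
\begin{equation}\label{eq:thetaT}
\Theta(P^T)\le\sqrt{T\log\Delta}\,\sum_{n\ge1}\sqrt{C_k\,n\,(nT)^{-k/2}}=O\big(T^{-(k-2)/4}\big).
\end{equation}
So there is $T=O(\lambda^{-4/(k-2)})$ with $100\,\Theta(P^T)\le\mu/2$. Apply Proposition~\ref{prop:frog} with $B=V\setminus\Lambda$, let the finite set $\Lambda$ increase to $V$, and use Theorem~\ref{thm:main} with $\eps=\mu/2$. For $t=2mT$ this gives
\[
\bP_{\lambda,t}[|\cK|=\infty]\ge\frac\mu2\cdot\frac{\mu}{48}>0.
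\]
Hence $t_c(\lambda)=O(\lambda^{-1-4/(k-2)}\log(8/\lambda))$, and $k$ is arbitrary.
\end{proof}

\begin{remark}
The last paragraph does not use transitivity. It shows that $t_c(\lambda)<\infty$ for all $\lambda>0$ on every regular graph with $\sup_xP^{2n}(x,x)=O(n^{-k/2})$ for some $k>6$.
\end{remark}

\subsection{Frog models with infinite lifetime}
Now let $t=\infty$ and, as is customary, add one extra awake frog at $o$. We call the model \emph{recurrent} if almost surely every vertex is visited by infinitely many frogs, and \emph{transient} if almost surely no vertex is. On $\Z^d$, recurrence goes back to Telcs and Wormald~\cite{TW99} and Popov~\cite{Pop01}. On regular trees both behaviors occur~\cite{HJJ16}. For the related social network model, Hermon, Morris, Qin and Sly~\cite{HMQS20} showed that amenability decides whether there is a low-density phase. We prove the corresponding statement for frogs.

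\begin{theorem}[Amenability and recurrence]\label{thm:rec}
If $G$ is amenable, then the frog model is recurrent for every $\lambda>0$. If $G$ is nonamenable, then it is transient for all sufficiently small $\lambda$.
\end{theorem}

The second assertion is the well-known branching bound. The first rests on the following estimate for the model without the extra frog.

\begin{lemma}[Uniform reachability]\label{lem:reach}
If $G$ is amenable and $\lambda>0$, then $\inf_{y\in V}\bP_{\lambda,\infty}[y\in\cK]>0$.
\end{lemma}

\begin{proof}
We may assume $\lambda\le1$ and $y\ne o$. Suppose first that the growth is superpolynomial. By~\eqref{eq:thetaT}, there is an odd $T$ with $100\,\Theta(P^T)\le\eps:=\lambda/8$. As $T$ is odd, the graph $(V,\cE)$ for $J=P^T$ contains $G$, so it is connected, transitive and amenable. By the Burton--Keane theorem, $\P_{1+\eps}$ has at most one infinite cluster; see~\cite[Chapter~7]{LP16}. The Harris inequality and Theorem~\ref{thm:main} give $\P_{1+\eps}[o\leftrightarrow y]\ge(\eps/24)^2$. Proposition~\ref{prop:frog} with $B=\{y\}$ settles this case.

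For polynomial growth of degree $d$ we use a classical argument. If $d\le2$, the walk is recurrent and one frog at $o$ suffices. Let $d\ge3$, let $R$ be the distance from $o$ to $y$, and let $W$ be the ball of radius $R$ around $o$ in $G$. Below, $c$ denotes positive constants that depend only on $G$ and $\lambda$. By transience and the Gaussian heat-kernel bounds~\cite{HSC93,Del99}, a walk started anywhere in $W$ visits any given vertex of $W$ within $9R^2$ jumps with probability at least $cR^{2-d}$.

Split the frogs into $\lceil d/2\rceil$ independent batches of equal density. Suppose that the earlier batches have reached a set $S\subseteq W$ of size $s$, with $1\le s\le R^{d-2}$. The frogs of the next batch born in $S$ visit a given vertex of $W$ within $9R^2$ jumps with probability at least $csR^{2-d}$. The number $Z$ of vertices of $W$ visited in this way has mean at least $csR^2$. Also, $Z$ is at most $10R^2$ times a Poisson variable with mean at most $s$. By the Paley--Zygmund inequality, $Z\ge csR^2$ with probability at least $c$.

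Start from $S=\{o\}$, and after each round discard surplus vertices so that $s\le R^{d-2}$. After $\lceil d/2\rceil-1$ rounds we have $s\ge cR^{d-2}$ with probability at least $c$. The last batch then visits $y$ with probability at least $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Let $G$ be amenable, and split the Poisson frogs into two independent families of density $\lambda/2$. Let $\cK_x$ be the set reached from $x$ using only the first family. By Lemma~\ref{lem:reach} and transitivity, there is $c>0$ with $\bP[y\in\cK_x]\ge c$ for all $x$ and $y$.

Let $H(y,z)$ be the probability that a walk from $y$ ever visits $z$. Then $\sum_yH(y,o)=\infty$. This is clear if the walk is recurrent. Otherwise $H(y,o)$ is proportional to $\sum_nP^n(y,o)$, and $P^n$ has column sums one. Call $x$ \emph{good} if $\sum_{y\in\cK_x}H(y,o)=\infty$. Since $H(y,z)\ge H(y,o)H(o,z)$, this notion does not depend on the choice of $o$.

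For a finite set $B$, put $M_B=\sum_{y\in B}H(y,o)$. The random variable $\sum_{y\in B\cap\cK_x}H(y,o)$ is at most $M_B$ and has mean at least $cM_B$. It is therefore at least $cM_B/2$ with probability at least $c/2$. Letting $B$ increase to $V$ shows that $x$ is good with probability at least $c/2$.

Next we show that the extra frog almost surely visits a good vertex. Given $\delta\in(0,c/4)$, there is $R$ such that the event that $x$ is good differs by probability at most $\delta$ from an event determined by the frogs born within distance $R$ of $x$. By transitivity, one $R$ works for all $x$. The range of the extra frog is infinite and independent of the first family. For any $j$, choose $j$ of its vertices at pairwise distances greater than $2R$. The probability that none of them is good is at most $(1-c/4)^j+j\delta$. Letting $\delta\to0$ and then $j\to\infty$ proves the claim.

Once a good vertex $x$ is visited, all frogs in $\cK_x$ wake up. Condition on the first family and on the extra frog. For each $z$, the number of frogs of the second family that are born in $\cK_x$ and visit $z$ is Poisson with mean $\frac\lambda2\sum_{y\in\cK_x}H(y,z)=\infty$. This proves recurrence.

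If $G$ is nonamenable, then $P^n(o,z)\le\rho^n$ for some $\rho<1$. The paths of the woken frogs do not depend on the speed at which they are traversed, so we may let the frogs move in discrete time. The model is then dominated by a branching random walk in which each particle creates $\mathrm{Poisson}(\lambda)$ new particles at every step. The expected number of visits to $z$ is at most $\sum_n(1+\lambda)^{n+1}\rho^n$, which is finite if $(1+\lambda)\rho<1$.
\end{proof}

Table~\ref{tab} collects the results of this section.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Transitive graph $G$ & $d_r\,p_c(G_r)\to1$ & $t_c(\lambda)<\infty$ for all $\lambda$ & recurrent for all $\lambda$\\ \hline
superlinear polynomial growth & \cite{ST24} & \cite{ADHS25} & Theorem~\ref{thm:rec}\\ \hline
amenable, superpolynomial growth & Theorem~\ref{thm:spread} & Theorem~\ref{thm:frog} & Theorem~\ref{thm:rec}\\ \hline
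nonamenable & Theorem~\ref{thm:spread} & \cite{ADHS25} & false\\ \hline
\end{tabular}
\medskip
\caption{Where each statement is proved for the whole class. Recurrence on $\Z^d$ was known~\cite{TW99,Pop01}.}\label{tab}
\end{table}

We end with two questions that our method does not answer. For polynomial growth of degree at most six, $\Theta$ is infinite, which is why we quote~\cite{ST24,ADHS25} for polynomial growth. Does the conclusion of Theorem~\ref{thm:main} hold as soon as $\sup_x\sum_{n\ge1}J^n(x,x)$ is small in terms of $\eps$? Second, the branching heuristic suggests that $\lambda\,t_c(\lambda)\to\sum_{n\ge0}P^n(o,o)$ as $\lambda\downarrow0$ on transient transitive graphs. Theorem~\ref{thm:frog} confirms only the exponent, and only under superpolynomial growth.

\end{document}
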